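\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheoremstyle{Restated}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ \bfseries #3}}
\theoremstyle{Restated}
\newtheorem{thmn}{Theorem}

\title[Permutation bases for Grothendieck groups of toric varieties]{Permutation bases for Grothendieck groups of toric varieties and the Merkurjev--Panin conjecture}
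\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the action of the symmetry group of a fan on the Grothendieck group of its toric variety. We prove that $K_0$ of every smooth projective toric variety has a $\Z$-basis permuted by this group. This settles a question of Merkurjev and Panin from 1997, over an arbitrary field. The result extends to torus-equivariant $K$-theory and to toric stacks. The proof realizes the equivariant Grothendieck group as the top homology of a simplicial complex, and then indexes a basis of this homology by the critical points of an invariant Laurent polynomial.

We also identify the permuted set through a fixed point formula. For the permutahedral variety it is the Feichtner--Yuzvinsky basis. As an application, a smooth projective toric compactification of any torus has the same algebraic $K$-groups as an \'etale algebra.
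\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Toric varieties are algebraic varieties described by fans, and a symmetry of the fan acts on every invariant of the variety. Such actions arise in combinatorics, where a Weyl group acts on the fan of its chambers. They also arise in arithmetic, where the Galois group acts on the fan of a toric variety whose torus is not split. In both settings one would like to know whether the resulting modules are \emph{permutation modules}, that is, whether they have a basis permuted by the group.

The Chow rings of matroids are the model for a positive answer. The monomial basis of Feichtner and Yuzvinsky \cite{FY04} is permuted by the automorphisms of the matroid; see Angarone, Nathanson, and Reiner \cite{ANR25}. Liao \cite{Lia24} used it to write these rings as sums of permutation modules spanned by chains of flats. He then showed that the alternating sum of the graded pieces either vanishes or collapses, up to sign, to the top homology of a Cohen--Macaulay poset.

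For a general toric variety the graded pieces of the Chow ring are not permutation modules, even over $\Q$ (Example \ref{exa:hexagon}). Merkurjev and Panin found that the Grothendieck group behaves better. For a variety $X$ over a field $k$, write $X_s$ for its base change to a separable closure $k_s$.

\begin{thm}[\cite{MP97}]\label{thm:MP}
If $X$ is a smooth projective toric variety over $k$, then $K_0(X_s)$ is a direct summand of a permutation $\Gal(k_s/k)$-module.
\end{thm}

They asked whether $K_0(X_s)$ is always a permutation module itself. The affirmative statement is known as the \emph{Merkurjev--Panin conjecture}; see \cite{CT20}. It was proved for del Pezzo surfaces of degree $6$ by Blunk \cite{Blu10} and for all surfaces by Xie \cite{Xie18}. Invariant exceptional collections give further cases. Ballard, Duncan, and McFaddin \cite{BDM19} constructed them for toric Fano threefolds and other families, and Castravet and Tevelev \cite{CT20} did so for permutahedral varieties.

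A rational version of the problem goes back to Stembridge \cite{Ste94}. He asked whether the ungraded cohomology of the toric variety of a complete simplicial fan is a permutation representation, when the group acts properly on the fan. In a recent preprint, Gui, Qin, Shen, and Xiong \cite{GQSX26} answered this for smooth projective toric varieties and arbitrary actions, by an argument inspired by mirror symmetry. Theirs is the closest earlier result that we know, and the suggestion to look at the mirror is due to them. Their theorem and Theorem \ref{thm:MP} together do not imply the conjecture. For instance, a nonfree projective $\Z G$-module is a summand of a permutation module and has a permutation character \cite{Swa60}, but it has no permutation basis.

In this paper we prove the Merkurjev--Panin conjecture. Our first step resembles the mechanism of \cite{Lia24}, which passes from permutation modules of chains to a single homology group. We express the Grothendieck group as such a homology group, and then use Morse theory to return to a permutation basis. The results fall into three groups: the existence of the basis, the determination of the permuted set, and two consequences.

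\subsection{Permutation bases}
Let $\Sigma$ be a fan in a lattice $N$ with dual lattice $M$, and let $X_\Sigma$ be its toric variety.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a smooth projective fan, and let $G\le GL(N)$ preserve $\Sigma$. Then $K_0(X_\Sigma)$ has a $\Z$-basis permuted by $G$. In particular, $K_0(X_s)$ is a permutation $\Gal(k_s/k)$-module for every smooth projective toric variety $X$ over any field $k$.
\end{thm}

We deduce this from a statement about the ring $R(\Sigma)$ defined in Section \ref{subsec:K}. When $\Sigma$ is smooth, $R(\Sigma)$ is the torus-equivariant Grothendieck ring. The lattice $M$ acts on it by twisting with characters, and the module of coinvariants $K(\Sigma)$ is $K_0(X_\Sigma)$. For a stacky fan, $K(\Sigma)$ is the Grothendieck group of the toric Deligne--Mumford stack.

\begin{thm}\label{thm:equivariant}
Let $\Sigma$ be a projective stacky fan with a group of symmetries $G$. Then $R(\Sigma)$ has a $\Z$-basis $\tC$ that is permuted by $M\rtimes G$, and on which $M$ acts freely. Hence $K(\Sigma)\cong\Z[C]$ as $G$-modules, where $C=\tC/M$.
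\end{thm}

\subsection{The permuted set}
The set $C$ that we construct depends on choices, but its isomorphism class can be read off from the fan. Let $U=M_\R/M$. For a cone $S$, let $U_S\le U$ be the subgroup on which the vectors generating $S$ vanish in $\R/\Z$.

\begin{thm}\label{thm:marks}
The $G$-set $C$ in Theorem \ref{thm:equivariant} can be chosen so that, for every subgroup $H\le G$,
\[
   |C^H|=\sum_{S}\,|U_S^H|,
\]
where $S$ runs over the $H$-stable cones whose rays form exactly $\operatorname{rank}N^H$ orbits under $H$. These numbers determine $C$ up to isomorphism.
\end{thm}

\begin{cor}\label{cor:FY}
For the permutahedral variety with its action of $\Sym_r$, the $\Sym_r$-set $C$ is isomorphic to the Feichtner--Yuzvinsky basis of the Chow ring of the Boolean matroid $U_{r,r}$.
\end{cor}

\subsection{Nonsplit tori and complete fans}
Merkurjev and Panin described the $K$-groups of a smooth projective toric variety as direct summands of those of a separable algebra. When the open orbit has a rational point, it is no longer necessary to pass to a summand.

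\begin{cor}\label{cor:etale}
Let $X$ be a smooth projective toric variety over $k$ whose open orbit has a $k$-point. Let $A$ be the \'etale $k$-algebra corresponding to the Galois set $C$. Then $K_j(X)\cong K_j(A)$ for all $j\ge0$.
\end{cor}

Without projectivity we obtain a stable statement.

\begin{cor}\label{cor:complete}
Let $\Sigma$ be a smooth complete fan, and let $G\le GL(N)$ preserve $\Sigma$. Then there are finite $G$-sets $Y$ and $Y'$ such that $K_0(X_\Sigma)\oplus\Z[Y]\cong\Z[Y']$.
\end{cor}

Several ingredients of the proof have precedents. The correspondence between $K_0$ of a toric variety and the Lefschetz thimbles of its mirror is a basic part of toric mirror symmetry; see Iritani \cite{Iri09} and Abouzaid \cite{Abo09}. Our pair $(D,B)$ below is modeled on the skeleton of Fang, Liu, Treumann, and Zaslow \cite{FLTZ11}. Invariant Morse approximations for real representations were studied by Roberts \cite{Rob85}, and our use of an exit set follows Conley \cite{Con78}. We prove what we need of these directly, and we use no mirror theorem.

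Section \ref{sec:background} fixes notation and collects the background. Section \ref{sec:homology} identifies $R(\Sigma)$ with a homology group, and Section \ref{sec:morse} constructs the permutation basis. In Section \ref{sec:marks} we count fixed points and treat the permutahedral variety. Section \ref{sec:consequences} proves the last two corollaries, and Section \ref{sec:final} lists what remains open.

\section{Background}\label{sec:background}

\subsection{Fans and their symmetries}
Let $N$ be a lattice of rank $n\ge1$, and let $M$ be its dual.

\begin{defi}
A \emph{stacky fan} is a complete simplicial fan $\Sigma$ in $N_\R$, with set of rays $E$, together with a nonzero vector $v_\rho\in N$ on each ray $\rho\in E$. A \emph{group of symmetries} is a subgroup $G\le GL(N)$ that preserves $\Sigma$ and satisfies $gv_\rho=v_{g\rho}$.
\end{defi}

Such a group is finite. We identify each cone with its set of rays, so that $\Sigma$ is a simplicial complex on $E$. The fan is \emph{smooth} if $\{v_\rho\}_{\rho\in S}$ is a basis of $N$ for every maximal cone $S$. It is \emph{projective} if it is the normal fan of a polytope
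\begin{equation}\label{eq:P}
   P=\{u\in M_\R:\langle u,v_\rho\rangle\le a_\rho\text{ for all }\rho\in E\}.
\end{equation}
In that case the facets $F_\rho$ of $P$ with $\rho\in S$ have a common point if and only if $S\in\Sigma$. After replacing $P$ by the Minkowski sum $\sum_{g\in G}gP$, we may assume that $a_{g\rho}=a_\rho$ for all $g\in G$.

We set $\Gamma\coloneqq M\rtimes G$. We write $\det$ for the character $(m,g)\mapsto\det g=\pm1$ of $\Gamma$, and also for the corresponding module of rank one.

A \emph{toric variety over $k$} is a normal variety with an action of a $k$-torus that has a dense open orbit which is a torsor. If $X$ is smooth and projective, then $X_s\cong X_\Sigma$ for a smooth projective fan $\Sigma$. The Galois group acts on the cocharacter lattice $N$ through a group of symmetries of $\Sigma$. It permutes the invariant prime divisors $D_\rho$ as it permutes the rays; see \cite{MP97}.

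\subsection{Grothendieck rings}\label{subsec:K}
For a stacky fan $\Sigma$ and $m\in M$, put $x^m\coloneqq\prod_{\rho\in E}x_\rho^{\langle m,v_\rho\rangle}$, and define
\begin{align*}
   R(\Sigma)&\coloneqq\Z[x_\rho^{\pm1}:\rho\in E]\Big/\Big\langle\prod_{\rho\in S}(1-x_\rho):S\notin\Sigma\Big\rangle,\\
   K(\Sigma)&\coloneqq R(\Sigma)/\langle x^m-1:m\in M\rangle.
\end{align*}
Let $G$ permute the variables, and let $m\in M$ act as multiplication by $x^m$. This makes $R(\Sigma)$ a $\Gamma$-module, and $K(\Sigma)$ is its module of $M$-coinvariants.

\begin{thm}[\cite{Kly83,MP97,VV03,BH06}]\label{thm:presentation}
If $\Sigma$ is smooth and complete, then $x_\rho\mapsto[\mathcal O(D_\rho)]$ induces a ring isomorphism $K(\Sigma)\cong K_0(X_\Sigma)$ over any field. It also identifies $R(\Sigma)$ with the torus-equivariant Grothendieck ring. For any stacky fan, $K(\Sigma)$ is the Grothendieck ring of the associated complex toric Deligne--Mumford stack.
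\end{thm}

The classes $[\mathcal O(D_\rho)]$ and their inverses generate the ring. Hence the action of $G$, or of the Galois group, on $K_0$ agrees with the action on $K(\Sigma)$.

\subsection{Permutation modules}
For a $\Gamma$-set $Y$, let $\Z[Y]$ be the free abelian group on $Y$. The following standard fact lets us assemble a permutation basis from a filtration.

\begin{lem}\label{lem:split}
Let $Y$ and $Y'$ be $\Gamma$-sets, and suppose that the points of $Y'$ have finite stabilizers. Then every exact sequence $0\to\Z[Y]\to L\to\Z[Y']\to0$ of $\Gamma$-modules splits.
\end{lem}

\begin{proof}
Let $y\in Y'$ have stabilizer $H$. By Shapiro's lemma, $H^1(H,\Z[Y])$ is a direct sum of groups $\mathrm{Hom}(H',\Z)$ with $H'\le H$ finite, so it vanishes. Therefore $y$ has an $H$-fixed lift to $L$. Choose such a lift for one point in each orbit, and extend equivariantly.
\end{proof}

\section{The Grothendieck ring as a top homology group}\label{sec:homology}

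In \cite{Lia24}, following Stanley \cite{Sta82}, the chains of a poset with rank set $S$ span a permutation module $\alpha(S)$, and an alternating sum of these modules is a top homology group. In this section we set up the analogous description of $R(\Sigma)$, with the cones of $\Sigma$ in the role of the rank sets. We then realize the homology by a pair of subsets of $M_\C$.

\subsection{The inflated complex}
The following complex is an inflation of $\Sigma$ in the sense of Bj\"orner, Wachs, and Welker \cite{BWW05}, with infinitely many copies of each vertex.

\begin{defi}
Let $\hS$ be the simplicial complex on $E\times\Z$ whose faces are the sets $\{(\rho,k_\rho):\rho\in S\}$ with $S\in\Sigma$ and $k_\rho\in\Z$. The group $\Gamma$ acts on it by
\[
   m\cdot(\rho,k)=(\rho,k+\langle m,v_\rho\rangle),\qquad g\cdot(\rho,k)=(g\rho,k).
\]
For $S\in\Sigma$, let $\alpha(S)$ be the free abelian group on the faces lying over $S$.
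\end{defi}

We identify the face $\{(\rho,k_\rho):\rho\in S\}$ with the monomial $\prod_{\rho\in S}x_\rho^{k_\rho}$. Then $\alpha(S)=\Z[x_\rho^{\pm1}:\rho\in S]$. For $J\subseteq S$, let $f\mapsto f|_J$ be the map $\alpha(S)\to\alpha(J)$ that sets $x_\rho=1$ for $\rho\notin J$. The same substitution defines a map $R(\Sigma)\to\alpha(J)$.

\begin{prop}\label{prop:top}
As $\Gamma$-modules, $\tilde H_{n-1}(\hS;\Z)\cong R(\Sigma)\otimes\det$.
\end{prop}

\begin{proof}
Fix an orientation of $N_\R$. Orient each top face of $\hS$ by ordering its rays so that the vectors $v_\rho$ form a positive basis. The group of top chains is then $\bigl(\bigoplus_{|S|=n}\alpha(S)\bigr)\otimes\det$ as a $\Gamma$-module. Each cone $J$ with $n-1$ rays lies in exactly two maximal cones $S$ and $S'$, and they induce opposite orientations on $J$. So a chain $(f_S)$ is a cycle if and only if
\begin{equation}\label{eq:walls}
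   f_S|_J=f_{S'}|_J\quad\text{for every such wall }J=S\cap S'.
\end{equation}
The map $f\mapsto(f|_S)_{|S|=n}$ from $R(\Sigma)$ to $\bigoplus\alpha(S)$ is $\Gamma$-equivariant. It remains to show that it is a bijection onto the solutions of \eqref{eq:walls}.

Write $\Z[x_\rho^{\pm1}]=\Z\oplus I_\rho$, where $I_\rho$ is the ideal generated by $1-x_\rho$, and put $I_L=\bigotimes_{\rho\in L}I_\rho$ for $L\subseteq E$. The ideal generated by $\prod_{\rho\in S}(1-x_\rho)$ is $\bigoplus_{L\supseteq S}I_L$. Hence
\[
   R(\Sigma)=\bigoplus_{L\in\Sigma}I_L,\qquad\alpha(S)=\bigoplus_{L\subseteq S}I_L,
\]
and the restriction maps are the projections. Condition \eqref{eq:walls} says that the $I_L$-components of $f_S$ and $f_{S'}$ agree whenever the wall $S\cap S'$ contains $L$. Since $\Sigma$ is complete, any two maximal cones containing $L$ are connected through such walls. Thus a solution of \eqref{eq:walls} is the same as a choice of one element of $I_L$ for each $L\in\Sigma$.
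\end{proof}

\subsection{A geometric model}\label{subsec:model}
From now until the end of Section \ref{sec:marks}, $\Sigma$ is projective and $P$ is a $G$-invariant polytope as in \eqref{eq:P}. Put $V\coloneqq M_\C$, and write its points as $z=u+2\pi i\theta$ with $u,\theta\in M_\R$. The group $\Gamma$ acts on $V$ by $(m,g)z=gz+2\pi im$, with finite stabilizers. Define
\[
   w_\rho(z)\coloneqq\exp\bigl(\langle z,v_\rho\rangle-a_\rho\bigr)\qquad(\rho\in E).
\]
These functions are invariant under $M$ and are permuted by $G$. Consider the closed $\Gamma$-stable sets
\begin{align*}
   D&\coloneqq\{z\in V:|w_\rho(z)|\le1\text{ for all }\rho\}=P+2\pi iM_\R,\\
   B&\coloneqq\{z\in D:|w_\rho(z)|=1\text{ and }\re w_\rho(z)\ge0\text{ for some }\rho\}.
\end{align*}
The quotient $D/M\cong P\times U$ is compact.

\begin{prop}\label{prop:nerve}
As $\Gamma$-modules, $H_n(D,B;\Z)\cong R(\Sigma)\otimes\det$.
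\end{prop}

\begin{proof}
The set $D$ is convex, so $H_n(D,B)\cong\tilde H_{n-1}(B)$. The set $B$ is the union of the convex sets
\[
   B_{\rho,k}\coloneqq\{u+2\pi i\theta:u\in F_\rho,\ |\langle\theta,v_\rho\rangle-k|\le\tfrac14\},\qquad(\rho,k)\in E\times\Z,
\]
and $\Gamma$ permutes them as it permutes the vertices of $\hS$. For fixed $\rho$ they are pairwise disjoint. The vectors of a cone are linearly independent, so a family of these sets has a common point exactly when it is indexed by a face $F$ of $\hS$. Denote the intersection by $B_F$.

We now apply the nerve theorem in a form that respects $\Gamma$. The hyperplanes $\langle\theta,v_\rho\rangle\in\frac14+\frac12\Z$ cut $M_\R$ into polytopes. Their products with the faces of $P$ form a $\Gamma$-invariant cell structure on $D$, in which every $B_F$ is a subcomplex. Form the Mayer--Vietoris double complex $\bigoplus_FC_*(B_F)$, summed over the nonempty oriented faces of $\hS$. Its augmentation to $C_*(B)$ is a quasi-isomorphism, because for each cell of $B$ the faces $F$ whose $B_F$ contains that cell form a simplex. Its augmentation to $C_*(\hS)$ is a quasi-isomorphism, because each $B_F$ is convex. Both augmentations commute with $\Gamma$. Hence $\tilde H_{n-1}(B)\cong\tilde H_{n-1}(\hS)$, and Proposition \ref{prop:top} applies.
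\end{proof}

\section{Permutation bases from critical points}\label{sec:morse}

In this section we prove Theorems \ref{thm:equivariant} and \ref{thm:main}. We compute $H_n(D,B)$ a second time, using the real part of a small invariant perturbation of
\[
   W_0\coloneqq\sum_{\rho\in E}w_\rho.
\]
The critical values filter the homology, and the quotients are permutation modules up to the twist by $\det$. We regard $W_0$ as a Laurent polynomial on the algebraic torus $\T\coloneqq V/2\pi iM$.

\subsection{An invariant Morse function}
We first control $W_0$ near the boundary of $D$. For each $S\in\Sigma$ and $\rho\in S$, choose $m_{S,\rho}\in M_\R$ with $\langle m_{S,\rho},v_{\rho'}\rangle=\delta_{\rho\rho'}$ for all $\rho'\in S$. Let $\kappa\ge1$ be an upper bound for all the sums $\sum_{\rho'\in E}|\langle m_{S,\rho},v_{\rho'}\rangle|$.

If $S\notin\Sigma$, then $\max_{\rho\in S}(a_\rho-\langle u,v_\rho\rangle)$ is positive on $P$, so it has a positive minimum there. Dilating $P$ multiplies these minima by the same factor. We may therefore fix a dilation of $P$ for which
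\begin{equation}\label{eq:face}
   S(z)\coloneqq\Bigl\{\rho\in E:|w_\rho(z)|\ge\frac1{4\kappa}\Bigr\}\in\Sigma\qquad\text{for every }z\in D.
\end{equation}
For $z\in D$, put $I(z)\coloneqq\{\rho:|w_\rho(z)|\ge\frac12\}\subseteq S(z)$. Call $D'\coloneqq\{z\in D:I(z)\ne\emptyset\}$ the \emph{rim} of $D$. It contains $\partial D$. For $z\in D'$, define a vector field on $V$ by
\[
   \xi_z\coloneqq\sum_{\rho\in I(z)}\frac{1}{w_\rho}\,m_{S(z),\rho}.
\]
Here the real tangent spaces of $V$ are identified with $V$, so that $dw_\rho(\xi)=w_\rho\langle\xi,v_\rho\rangle$.

\begin{lem}\label{lem:rim}
Let $z\in D'$. Then $dw_\rho(\xi_z)=1$ identically for each $\rho\in I(z)$, and $\re dW_0(\xi_z)\ge\frac12$ at the point $z$.
\end{lem}

\begin{proof}
By the choice of the vectors $m_{S,\rho}$, the function $dw_\rho(\xi_z)$ equals $1$ for $\rho\in I(z)$ and $0$ for $\rho\in S(z)\setminus I(z)$. At the point $z$, the remaining terms of $dW_0(\xi_z)$ have total absolute value at most $|I(z)|\cdot2\cdot\kappa\cdot\frac1{4\kappa}=\frac12|I(z)|$.
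\end{proof}

The next lemma uses the fact that $V$ is the complexification of a real representation.

\begin{lem}\label{lem:perturb}
There is a $G$-invariant Laurent polynomial $W$ on $\T$ such that all critical points of $W$ are nondegenerate, and $\re dW(\xi_z)>0$ at $z$ for every $z\in D'$.
\end{lem}

\begin{proof}
Choose a finite-dimensional $G$-stable space $L$ of Laurent polynomials that realizes arbitrary $2$-jets simultaneously at any $|G|$ distinct points. For example, embed $\T$ in an affine space, and take the span of the $G$-translates of the polynomials of degree at most $3|G|$. Let $p\in\T$ have stabilizer $H$. Every $H$-invariant $2$-jet at $p$ is realized by an element of $L^G$: transport the jet along the orbit of $p$, realize the resulting jets in $L$, and average over $G$.

Fix $H\le G$, and put $d=\dim V^H$. The points with stabilizer exactly $H$ form an open subset $\T_H$ of the fixed subgroup $\T^H$, so $\dim\T_H\le d$. For $p\in\T_H$, sending $\ell$ to the first and second derivatives of $W_0+\ell$ at $p$ gives a surjective affine map
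\[
   L^G\longrightarrow(V^*)^H\oplus(\mathrm{Sym}^2V^*)^H.
\]
The point $p$ is a degenerate critical point exactly when the image has the form $(0,q)$ with $q$ degenerate. The space $(\mathrm{Sym}^2V^*)^H$ contains a nondegenerate form, namely the complexification of an invariant inner product on $M_\R$. So these images form a subvariety of codimension at least $d+1$.

It follows that the pairs $(p,\ell)\in\T_H\times L^G$ for which $p$ is a degenerate critical point of $W_0+\ell$ form a variety of dimension less than $\dim L^G$. There are finitely many subgroups $H$. Hence $W=W_0+\ell$ has only nondegenerate critical points for all $\ell$ in a dense subset of $L^G$.

The vectors $\xi_z(z)$, for $z\in D'$, are bounded, and $D/M$ is compact. By Lemma \ref{lem:rim}, the second condition holds for all sufficiently small $\ell$.
\end{proof}

Fix such a $W$, view it as a $\Gamma$-invariant function on $V$, and set $f\coloneqq\re W$. The functions $f$ and $W$ have the same critical points. Let
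\[
   \tC\coloneqq\{p\in D:dW(p)=0\},\qquad C\coloneqq\tC/M.
\]
The set $\tC$ avoids the rim, $M$ acts freely on it, and $C$ is finite.

Let $p\in\tC$ have stabilizer $\Gamma_p$. By the equivariant Morse lemma \cite[Section 4]{Was69}, there is a $\Gamma_p$-stable decomposition $V=Y_+\oplus Y_-$ of the real tangent space, together with $\Gamma_p$-equivariant coordinates $(y_+,y_-)\in Y_+\oplus Y_-$ near $p$, such that
\begin{equation}\label{eq:chart}
   f=f(p)+|y_+|^2-|y_-|^2.
\end{equation}
We choose these charts for one point in each orbit and transport them by $\Gamma$.

\begin{lem}\label{lem:sign}
We have $Y_+\otimes_\R\C\cong V$ as representations of $\Gamma_p$. In particular, $\dim Y_+=n$, and $\Gamma_p$ acts on the orientations of $Y_+$ by $\det$.
\end{lem}

\begin{proof}
The Hessian of $f$ is the real part of a complex quadratic form, so it changes sign under multiplication by $i$. Hence $Y_+\cap iY_+=0$ and $Y_-\cap iY_-=0$. Both spaces therefore have real dimension at most $n$, and so exactly $n$. Thus $V=Y_+\oplus iY_+$.
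\end{proof}

\subsection{A flow with exit set $B$}

\begin{lem}\label{lem:field}
There is a complete smooth $\Gamma$-invariant vector field $\xi$ on $V$ with the following properties.
\begin{itemize}
\item[(a)] $df(\xi)>0$ on $D\setminus\tC$.
\item[(b)] In some neighborhood of $D$, we have $dw_\rho(\xi)=1$ wherever $|w_\rho|\ge\frac12$.
\item[(c)] For some $\eta>0$, the charts $O_p=\{|y_+|<\eta,\ |y_-|<\eta\}$ with $p\in\tC$ are pairwise disjoint and lie in $D\setminus D'$, and $\xi=(y_+,-y_-)$ on each of them.
\end{itemize}
\end{lem}

\begin{proof}
We work on $\T$ and first find suitable fields locally. Near a point of $\tC$, use $(y_+,-y_-)$ on a chart that is slightly larger than $O_p$ and on which all $|w_\rho|<\frac12$. Near a noncritical point of $D\setminus D'$, use the gradient of $f$ on a neighborhood where all $|w_\rho|<\frac12$. Near a point $z\in D'$, use $\xi_z$ on a neighborhood where $df(\xi_z)>0$ and where $|w_\rho|<\frac12$ for all $\rho\notin I(z)$. These fields satisfy (a) and (b) on their domains, by Lemmas \ref{lem:rim} and \ref{lem:perturb}.

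The compact set $D/M$ is covered by the larger charts and by finitely many neighborhoods of the other two kinds, which we may take disjoint from the sets $O_p$. Glue the local fields by compactly supported functions whose sum is $1$ near $D/M$, and average over $G$. Conditions (a) and (b) are convex and $G$-invariant, so they are preserved. So is (c), since the charts were chosen equivariantly. The resulting field has compact support on $\T$, and its lift to $V$ is complete.
\end{proof}

Let $\varphi_s$ be the flow of $\xi$.

\begin{lem}\label{lem:exit}
If $z\in B$, then $\varphi_s(z)\notin D$ for all small $s>0$. If $z\in D\setminus B$, then $\varphi_s(z)\in D$ for all small $s>0$. Consequently, a trajectory that starts in $D$ stays in $D$ until it meets $B$.
\end{lem}

\begin{proof}
Suppose that $|w_\rho(z)|=1$. By (b), we have $w_\rho(\varphi_s(z))=w_\rho(z)+s$ for small $s$. So
\[
   |w_\rho(\varphi_s(z))|^2=1+2s\re w_\rho(z)+s^2.
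\]
For small $s>0$, this exceeds $1$ if $\re w_\rho(z)\ge0$, and is less than $1$ otherwise. This proves the first two statements. The last follows because $D$ is closed.
\end{proof}

\subsection{The filtration by critical values}
For $r\in\R$, put
\[
   D_r\coloneqq B\cup\{z\in D:f(z)\ge r\}.
\]
Then $D_r=B$ for $r\gg0$, and $D_r=D$ for $r\ll0$. By a \emph{critical value} we mean one of the finitely many values of $f$ on $\tC$. For a critical value $c$, put $\tC_c\coloneqq\{p\in\tC:f(p)=c\}$.

\begin{prop}\label{prop:step}
\begin{itemize}
\item[(i)] If $[r,r']$ contains no critical value, then $H_*(D_r,D_{r'})=0$.
\item[(ii)] Let $c$ be a critical value, and let $r=c-\varepsilon$ and $r'=c+\varepsilon$. Assume that $0<\varepsilon<\eta^2$ and that $[r,r']$ contains no other critical value. Then $H_j(D_r,D_{r'})=0$ for $j\ne n$, and
\[
   H_n(D_r,D_{r'})\cong\Z[\tC_c]\otimes\det
\]
as $\Gamma$-modules.
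\end{itemize}
\end{prop}

\begin{proof}
In case (i), put $\Delta=\emptyset$. In case (ii), let $\Delta$ be the union over $p\in\tC_c$ of the closed discs
\[
   \Delta_p\coloneqq\{y_+=0,\ |y_-|^2\le\varepsilon\}\subset O_p.
\]
We claim that $D_{r'}$ is a $\Gamma$-equivariant deformation retract of $D_r\setminus\Delta$. For $z\in D_r\setminus\Delta$, let $t(z)\ge0$ be the first time at which the trajectory of $z$ meets $D_{r'}$. Until that time, the trajectory stays in $D$ by Lemma \ref{lem:exit}, and hence in $D_r$ by (a). It does not enter $\Delta$, since by (c) a backward trajectory can leave $\Delta_p$ only into the region $f<r$.

First we show that $t(z)$ is finite. Otherwise the whole forward trajectory lies in $D$ and satisfies $r\le f<r'$. Its image in the compact set $D/M$ has a nonempty connected limit set, which consists of critical points by (a). So the trajectory converges to a point $p\in\tC$ with $r\le f(p)\le r'$. This is impossible in case (i). In case (ii), property (c) shows that the trajectory eventually lies in $\Delta_p$, which we have excluded.

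Next we show that $t$ is continuous. It is lower semicontinuous because $D_{r'}$ is closed. Let $s$ be slightly larger than $t(z)$. If $\varphi_{t(z)}(z)\in B$, then $\varphi_s(z)\notin D$. If not, then $f(\varphi_s(z))>r'$, because $r'$ is not a critical value. Both conditions are open. If a nearby point $z'\in D_r\setminus\Delta$ satisfies either of them, then $t(z')\le s$ by Lemma \ref{lem:exit}. So $t$ is also upper semicontinuous.

The homotopy $(z,\lambda)\mapsto\varphi_{\lambda t(z)}(z)$, with $0\le\lambda\le1$, now proves the claim, and (i) follows. In case (ii), the claim and excision give
\[
   H_*(D_r,D_{r'})\cong H_*(D_r,D_r\setminus\Delta)\cong\bigoplus_{p\in\tC_c}H_*\bigl(O_p\cap D_r,\ (O_p\cap D_r)\setminus\Delta_p\bigr).
\]
By \eqref{eq:chart}, the set $O_p\cap D_r$ is defined in $O_p$ by $|y_-|^2\le\varepsilon+|y_+|^2$, and $\Delta_p$ is its intersection with $\{y_+=0\}$. Scaling $y_-$ to zero retracts the pair indexed by $p$ onto an open ball in $Y_+$ relative to the punctured ball. By Lemma \ref{lem:sign}, the homology of this pair is $\Z$ in degree $n$, and $\Gamma_p$ acts on it by $\det$. The group $\Gamma$ permutes the summands as it permutes $\tC_c$, which proves (ii).
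\end{proof}

We can now prove the equivariant theorem. For convenience we repeat its statement.

\begin{thmn}[\ref{thm:equivariant}]
Let $\Sigma$ be a projective stacky fan with a group of symmetries $G$. Then $R(\Sigma)$ has a $\Z$-basis $\tC$ that is permuted by $M\rtimes G$, and on which $M$ acts freely. Hence $K(\Sigma)\cong\Z[C]$ as $G$-modules, where $C=\tC/M$.
\end{thmn}

\begin{proof}
Let $r$ decrease through the critical values. We show by induction that, whenever $r$ is not a critical value, the homology of $(D_r,B)$ is concentrated in degree $n$ and
\[
   H_n(D_r,B)\otimes\det\cong\Z[\{p\in\tC:f(p)>r\}].
\]
This is clear for $r\gg0$. By Proposition \ref{prop:step} (i), nothing changes between critical values. At a critical value $c$, Proposition \ref{prop:step} (ii) and the exact sequence of the triple $(D_r,D_{r'},B)$ show that the homology stays in degree $n$. They also give an exact sequence
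\[
   0\to H_n(D_{r'},B)\otimes\det\to H_n(D_r,B)\otimes\det\to\Z[\tC_c]\to0.
\]
This sequence splits by Lemma \ref{lem:split}, which completes the induction.

For $r\ll0$, Proposition \ref{prop:nerve} now gives $R(\Sigma)\cong H_n(D,B)\otimes\det\cong\Z[\tC]$. Taking $M$-coinvariants gives $K(\Sigma)\cong\Z[C]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:equivariant} with the primitive generators $v_\rho$, and use Theorem \ref{thm:presentation}. For the second statement, take $G$ to be the image of $\Gal(k_s/k)$ in $GL(N)$.
\end{proof}

\begin{rem}
The field $k$ enters only through Theorem \ref{thm:presentation}. The complex analysis takes place on the auxiliary torus $\T$, so there is no restriction on the characteristic. Tensoring Theorem \ref{thm:main} with $\Q$ and applying the Chern character recovers the theorem of \cite{GQSX26}.
\end{rem}

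\section{Fixed points and the permutahedral variety}\label{sec:marks}

We first count the fixed points of $C$, by an alternating sum over the cones of $\Sigma$. We then compare $C$ with the Feichtner--Yuzvinsky basis.

\subsection{The fixed point formula}
Recall that $U=M_\R/M$ and
\[
   U_S=\{\theta\in U:\langle\theta,v_\rho\rangle=0\text{ in }\R/\Z\text{ for all }\rho\in S\}.
\]

\begin{thmn}[\ref{thm:marks}]
The $G$-set $C$ in Theorem \ref{thm:equivariant} can be chosen so that $|C^H|=\sum_S|U_S^H|$ for every $H\le G$, where $S$ runs over the $H$-stable cones whose rays form exactly $\operatorname{rank}N^H$ orbits under $H$. These numbers determine $C$ up to isomorphism.
\end{thmn}

\begin{proof}
Let $C$ be the set constructed in Section \ref{sec:morse}. Put $d=\operatorname{rank}N^H=\dim V^H$, and write $\bar D=D/M$ and $\bar B=B/M$. We compute the Euler characteristic $\chi(\bar D^H,\bar B^H)$ in two ways.

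All the retractions in the proof of Proposition \ref{prop:step} are $\Gamma$-equivariant. So they descend to $\bar D$ and restrict to the $H$-fixed sets. The chart around a point of $C$ contains $H$-fixed points only if its center lies in $C^H$. In that case it contributes a ball in $Y_+^H$ relative to the punctured ball, and $\dim Y_+^H=d$ by Lemma \ref{lem:sign}. Hence
\begin{equation}\label{eq:euler}
   \chi(\bar D^H,\bar B^H)=(-1)^d\,|C^H|.
\end{equation}

For $S\subseteq E$, let $\bar B_S$ be the set of points of $\bar D$ at which $|w_\rho|=1$ and $\re w_\rho\ge0$ for all $\rho\in S$. Thus $\bar B_\emptyset=\bar D$, and $\bar B_S$ is empty unless $S\in\Sigma$. On $\bar D^H$, the function $w_\rho$ depends only on the $H$-orbit of $\rho$. Inclusion--exclusion over the orbits therefore gives
\begin{equation}\label{eq:IE}
   \chi(\bar D^H,\bar B^H)=\sum_{\substack{S\in\Sigma\\ HS=S}}(-1)^{|S/H|}\,\chi(\bar B_S^H).
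\end{equation}

Fix an $H$-stable cone $S$. The sums of the vectors $v_\rho$ over the $H$-orbits in $S$ are linearly independent in $N_\R^H$. So the homomorphism
\[
   \pi:U^H\longrightarrow(\R/\Z)^{S/H},\qquad\theta\longmapsto(\langle\theta,v_\rho\rangle)_\rho,
\]
is surjective. Its kernel $U_S^H$ is a compact abelian Lie group of dimension $d-|S/H|$. The set $\bar B_S^H$ is the product of $\pi^{-1}([-\frac14,\frac14]^{S/H})$ with the fixed set of a face of $P$, which is nonempty and convex. Hence $\bar B_S^H$ is homotopy equivalent to $U_S^H$. Its Euler characteristic is $|U_S^H|$ if $|S/H|=d$, and $0$ otherwise.

Comparing \eqref{eq:euler} and \eqref{eq:IE} gives the formula. By Burnside's theorem, a finite $G$-set is determined by its numbers of fixed points under all subgroups.
\end{proof}

\subsection{Special case of the permutahedral variety}
Let $r\ge2$ and $N=\Z^r/\Z(1,\ldots,1)$. The fan of the permutahedral variety has a ray generated by $\sum_{i\in F}e_i$ for each nonempty proper subset $F\subset[r]$, and its cones are the chains of such subsets. Its rational Chow ring is the Chow ring of $U_{r,r}$. By \cite{FY04}, this ring has the $\Sym_r$-stable basis
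\[
   FY(U_{r,r})=\left\{x_{F_1}^{b_1}\cdots x_{F_j}^{b_j}:\ \substack{\emptyset=F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_j\subseteq[r]\\ 1\le b_i\le|F_i|-|F_{i-1}|-1}\right\}.
\]

\begin{proof}[Proof of Corollary \ref{cor:FY}]
Let $H\le\Sym_r$ have orbits of sizes $\lambda_1,\ldots,\lambda_\ell$ on $[r]$, so that $\operatorname{rank}N^H=\ell-1$. An $H$-stable chain consists of unions of orbits. Hence the cones in Theorem \ref{thm:marks} correspond to the $\ell!$ orderings of the orbits. For each of them, $U_S$ is the group of elements of $(\R/\Z)^r$ whose coordinates sum to zero on every orbit. Such an element is fixed by $H$ exactly when it is constant on every orbit. Therefore
\[
   |C^H|=\ell!\,\lambda_1\cdots\lambda_\ell.
\]
In particular, $|C^H|$ depends only on the orbits of $H$. The same is true of $|FY(U_{r,r})^H|$, since a monomial is fixed exactly when all its sets $F_i$ are unions of orbits. So it suffices to compare the two numbers when $H$ is generated by one permutation $\sigma$. In that case they are the traces of $\sigma$ on $K_0\otimes\Q$ and on the rational Chow ring, and these agree by the Chern character.
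\end{proof}

\begin{exa}\label{exa:hexagon}
Let $r=3$, and enlarge the group to $G=\Sym_3\times\{\pm1\}$. The degree one part of the rational Chow ring is the sum of the trivial representation, the sign representation of $\{\pm1\}$, and the two-dimensional irreducible representation of $\Sym_3$. It has one trivial summand, so a permutation basis would be a single orbit of size $4$. The only subgroup of index $4$ is normal with abelian quotient. Hence there is no such basis.

On the other hand, up to a constant factor and a choice of coordinates,
\[
   W_0=x+y+xy+\frac1x+\frac1y+\frac1{xy}.
\]
This function has six critical points, all nondegenerate and in $D/M$. With $\omega=e^{2\pi i/3}$, they form the orbits
\[
   \{(1,1)\},\qquad\{(\omega,\omega),(\omega^2,\omega^2)\},\qquad\{(1,-1),(-1,1),(-1,-1)\}.
\]
So $K_0$ has a permutation basis with orbits of sizes $1$, $2$, and $3$, in agreement with \cite{Blu10}.
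\end{exa}

\section{Nonsplit tori and nonprojective varieties}\label{sec:consequences}

\subsection{Higher $K$-groups}
We use the following descent theorem of Merkurjev and Panin.

\begin{thm}[{\cite[Section 5]{MP97}}]\label{thm:descent}
Let $X$ be a smooth projective toric variety over $k$ whose open orbit has a $k$-point. Then the map $K_0(X)\to K_0(X_s)^{\Gal(k_s/k)}$ is bijective.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:etale}]
For smooth projective $k$-schemes $Z$ and $Z'$, a class in $K_0(Z\times Z')$ induces maps $K_j(Z)\to K_j(Z')$. This is compatible with the composition of correspondences, and the class of the diagonal induces the identity. So it suffices to find mutually inverse correspondences between $X$ and $Y=\operatorname{Spec}A$.

Let $(b_c)_{c\in C}$ be a permutation basis of $K_0(X_s)$. By Theorem \ref{thm:presentation}, $K_0(X_s\times X_s)=K_0(X_s)\otimes K_0(X_s)$. So the class of the diagonal is $\sum_cb_c'\otimes b_c$ for unique elements $b_c'$. This class acts as the identity, which means that $\chi(b_{c'}b_c')=\delta_{cc'}$. It is also Galois invariant, so the Galois group permutes the $b_c'$ as it permutes the $b_c$.

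Since $Y(k_s)=C$, the families $(b_c)$ and $(b'_c)$ define invariant classes on $(Y\times X)_s$ and $(X\times Y)_s$. By the previous paragraph, they are mutually inverse over $k_s$. They descend to $k$ by Theorem \ref{thm:descent}, applied to $X$ over each field factor of $A$. The groups $K_0(X\times X)$ and $K_0(Y\times Y)$ inject into their counterparts over $k_s$, the first by Theorem \ref{thm:descent} again. Hence the descended classes are mutually inverse.
\end{proof}

\subsection{Complete fans}
The Feichtner--Yuzvinsky basis reflects an iterated blowup formula, with one induced module for each orbit of centers. The same decomposition reduces complete fans to projective ones. Call a $G$-lattice \emph{stably permutation} if it becomes a permutation lattice after a permutation lattice is added to it.

\begin{proof}[Proof of Corollary \ref{cor:complete}]
By Theorem \ref{thm:presentation}, we may work over $\C$. We use induction on the dimension, the case of a point being trivial. Let $X=X_\Sigma$, with torus $T$. By the toric Chow lemma, there is a nonzero $T$-invariant ideal sheaf $\mathcal J$ whose blowup $X''$ is projective. The ideal $\mathcal I=\prod_{g\in G}g\mathcal J$ is invariant under $T\rtimes G$.

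Functorial principalization \cite[Theorem 3.35]{Kol07} gives a sequence of blowups $X_e\to\cdots\to X_0=X$ along smooth centers that makes $\mathcal I$ invertible. It commutes with all automorphisms preserving $\mathcal I$, so the centers are invariant under $T\rtimes G$. Since $\mathcal J$ becomes invertible too, the projective morphism $X_e\to X$ factors through $X''$. Hence $X_e$ is a smooth projective toric variety, and $K_0(X_e)$ is a permutation lattice by Theorem \ref{thm:main}.

Each center is a disjoint union of orbit closures $Z$. These are smooth complete toric varieties of smaller dimension, and the stabilizer $G_Z$ acts on $Z$ by symmetries of its fan. The blowup formula \cite{Tho93} is compatible with automorphisms, and gives
\[
   K_0(X_{i+1})\cong K_0(X_i)\oplus\bigoplus_Z\mathrm{Ind}_{G_Z}^G\,K_0(Z)^{\oplus(\operatorname{codim}Z-1)},
\]
where $Z$ runs over representatives of the $G$-orbits of components of the center. By induction, the added summands are stably permutation. So if $K_0(X_{i+1})$ is stably permutation, then so is $K_0(X_i)$. Descending from $i=e-1$ to $i=0$ finishes the proof.
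\end{proof}

\section{Some further questions}\label{sec:final}

Castravet and Tevelev \cite{CT20} raised the stronger question of whether smooth projective toric varieties have full exceptional collections invariant under the symmetries of the fan. Theorem \ref{thm:main} removes the obstruction coming from the $G$-module $K_0$, and Theorem \ref{thm:marks} gives a candidate for the $G$-set indexing such a collection. Mirror symmetry suggests that the critical points in $C$ should give the collection itself, but we do not prove this.

Projectivity is used to construct the domain $D$. We do not know whether the summand $\Z[Y]$ in Corollary \ref{cor:complete} can be omitted. For a singular simplicial fan, Theorem \ref{thm:equivariant} concerns the toric stack and not the coarse variety, so it does not answer Stembridge's question in that case.

Finally, our basis is not explicit, since it depends on a perturbation and on the splittings in Lemma \ref{lem:split}. In view of Corollary \ref{cor:FY}, a combinatorial model for $C$ would extend the Feichtner--Yuzvinsky monomials to all smooth projective fans.

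\end{document}
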